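\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\PJ}{\mathbf P_{\!J}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
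\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\HS}{\mathrm{HS}}

\title[Singular SPDEs Beyond the Variance Threshold]{Singular SPDEs Beyond the Variance Threshold:\\An Exact Existence Criterion for the KPZ Equation and an Obstruction to the Anderson Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H17; Secondary 60H15, 60G15, 60H25, 60L20}
\keywords{KPZ equation, Anderson Hamiltonian, variance blow-up, subcriticality, one-quarter threshold, Hilbert--Schmidt obstruction}

\begin{document}

\begin{abstract}
For a Gaussian noise on $\R\times\R^d$ that is white in time and has spatial spectral measure $\nu$, put
\[
 \sB(\nu):=\iint\frac{\nu(\dd k)\,\nu(\dd k')}{(1+|k|^2)(1+|k-k'|^2)}.
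\]
We prove that the KPZ equation has a solution with finite point values if and only if $\sB(\nu)<\infty$. The dimension and the measure $\nu$ are arbitrary.

When the integral is finite, the spatially regularized Cole--Hopf solutions converge. When it is infinite, they escape every bounded interval, whatever constants are subtracted. More strongly, no random Feynman--Kac measure is then both Galilean invariant and driven by the given noise. This statement involves no moments, no locality and no approximation scheme, and it allows additional randomness. For fractional noise on the line the boundary is the Hurst index $1/4$, which lies on the side of nonexistence.

The same mechanism applies to $-\Delta+\xi$ with a Gaussian potential $\xi$. No semibounded self-adjoint realization exists for white noise in dimension four or higher. For power-law noise, in both models, subcriticality and the finite-variance hypothesis of the BPHZ theorem are necessary, endpoints included.
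\end{abstract}

\maketitle

\section{Introduction}

\subsection{From the one-quarter threshold to variance blow-up}

The solution theory of singular stochastic PDEs rests on two hypotheses \cite{Hairer2014,ChandraHairer,HairerSteele}. The first is \emph{subcriticality}: the nonlinearity must become weak at small scales. The second is a \emph{finite-variance} condition: every composite term of the perturbative expansion must be more regular than white noise. Counterterms remove divergent expectations, but they do not remove divergent variances. When the second hypothesis fails one speaks of variance blow-up \cite{Hairer2025}.

The oldest example is a differential equation driven by fractional Brownian motion of Hurst index $H$. It is subcritical for every $H>0$, yet the canonical L\'evy area exists only for $H>1/4$ \cite{CoutinQian}. In this example the barrier is now known to be intrinsic. Chevyrev and Ferrucci \cite{ChevyrevFerrucci} proved that no local square-integrable lift exists for $H\le1/4$. Han \cite{Han} removed the moment assumption and deduced that the Heisenberg equation has no local solution flow.

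For stochastic PDEs the available information is of a different kind. One knows that certain diagrams diverge, and that the equations have limits once the noise or the nonlinearity is multiplied by a vanishing constant \cite{Hairer2025,GerencserToninelli,GerencserHsu,DareiotisGerencser}. Neither fact excludes a solution of the original equation. The expansion of the Heisenberg equation stops at second order, but that of a nonlinear PDE does not, and beyond the threshold there is no estimate on its remainder. A divergent term could therefore be an artefact of the expansion.

We show that it is not, for the KPZ equation and for the Anderson Hamiltonian. For KPZ we find the exact boundary of existence among all stationary Gaussian noises that are white in time.

\subsection{Solutions and the KPZ phase transition}

Throughout, $\nu$ is a symmetric Radon measure on $\R^d$, $d\ge1$. The noise has covariance
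\[
 \E[\xi(t,x)\xi(s,y)]=\delta(t-s)R(x-y),
 \qquad R(x)=\int e^{ik\cdot x}\,\nu(\dd k).
\]
Periodic noise corresponds to a measure carried by a lattice. The equation is
\begin{equation}\label{eq:kpz}
 \partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\xi,\qquad h(0,\cdot)=0 .
\end{equation}
If $\nu$ is finite, its Cole--Hopf solution is $h=\log u$, where $u$ is the It\^o solution of $\partial_tu=\frac12\Delta u+u\xi$ with $u(0,\cdot)=1$. Let $P_\mu$ be Wiener measure on $\cW:=C([0,1];\R^d)$ with finite initial measure $\mu$. After reversing time in the noise, $\int u(1,x)\mu(\dd x)$ is the total mass $|Z|$ of the Feynman--Kac measure
\begin{equation}\label{eq:FK}
 Z(\dd\omega)=\exp\Bigl(\int_0^1\xi(t,\omega_t)\,\dd t-\tfrac12R(0)\Bigr)P_\mu(\dd\omega).
\end{equation}
In particular $h(1,0)=\log|Z|$ when $\mu=\delta_0$.

Two properties of \eqref{eq:FK} make sense for every $\nu$. To state the first, call
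\[
 f(t,x)=\int e^{ik\cdot x}\varphi(t,k)\,\nu(\dd k)
\]
a \emph{test potential} if $\varphi$ is a bounded Borel function on $[0,1]\times\R^d$ vanishing for large $|k|$. Put
\[
 \|f\|^2:=\int_0^1\!\!\int|\varphi|^2\,\dd\nu\,\dd t,
 \qquad f(\omega):=\int_0^1f(t,\omega_t)\,\dd t .
\]
Real test potentials are Cameron--Martin shifts of the noise, and $f(\omega)$ is bounded and continuous on $\cW$. To state the second, let $a\in\cW$ be piecewise linear with $a_0=0$. Write $\langle a,\omega\rangle:=\int\dot a\cdot\dd\omega$, which is a finite sum of increments, and $|a|^2:=\int|\dot a|^2\dd t$. Define
\begin{equation}\label{eq:theta}
 \int G\,\dd(\theta_aZ):=\int G(\omega-a)\,e^{\langle a,\omega\rangle-|a|^2/2}\,Z(\dd\omega).
\end{equation}
Then $\theta_a\theta_b=\theta_{a+b}$ and $\theta_aP_\mu=P_\mu$.

\begin{definition}[Solution]\label{def:solution}
A \emph{solution with spectral measure $\nu$} is a random finite nonzero Borel measure $Z$ on $\cW$ with the following properties.
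\begin{itemize}[leftmargin=2.6em]
\item[(N)] For every finite orthonormal family $f_1,\dots,f_n$ of real test potentials, $Z$ has the law of $e^{\sum_jg_jf_j}Z^0$, where $g$ is a standard Gaussian vector and $Z^0$ is a random measure independent of $g$.
\item[(G)] For every piecewise linear $a$ with $a_0=0$, the measure $\theta_aZ$ has the law of $Z$.
\end{itemize}
The solution is \emph{started in} $K\subset\R^d$ if it is carried by $\{\omega_0\in K\}$.
\end{definition}

Property (N) says that the smooth components of the noise act through the Feynman--Kac formula. The residual $Z^0$ is unspecified, so it may contain infinite counterterms and randomness unrelated to $\xi$. Property (G) is the Galilean invariance of \eqref{eq:kpz}, and it is the only trace of the Laplacian in the definition. We do not require $Z$ to be integrable, adapted, local, or a limit of approximations.

Besides the integral $\sB(\nu)$ of the abstract, we use
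\[
 \sD(\nu):=\int\frac{\nu(\dd k)}{1+|k|^2},
 \qquad
 \sS_i(\nu):=4^{-i}\iint_{|k-k'|<2^i}\frac{\nu(\dd k)\,\nu(\dd k')}{4^i+|k|^2}\quad(i\ge0).
\]
The first is Dalang's integral. Up to constants, $\sD$ and $\sB$ are the variances of the first and second Wiener chaos of $u(1,0)$.

\begin{theorem}[Existence criterion for the KPZ equation]\label{thm:kpz}
Let $d\ge1$ and let $\nu$ be a symmetric Radon measure on $\R^d$.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item Suppose $\sB(\nu)<\infty$. Then there is a solution $Z$ started at the origin. Let $m_n$ be real even Fourier multipliers with $|m_n|\le1$, $m_n\to1$ pointwise and $m_n^2\nu$ finite. The Cole--Hopf solutions driven by the regularized noises $m_n(-i\nabla)\xi$ satisfy
\[
 u_n(1,0)\to|Z|\ \text{ in }L^2,\qquad h_n(1,0)\to\log|Z|\ \text{ in probability}.
\]
\item Suppose $\sB(\nu)=\infty$. Then there is no solution started at the origin. If $h_n$ are the Cole--Hopf solutions for any finite spectral measures $\nu_n\to\nu$ vaguely, then
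\[
 \sup_{c\in\R}\Pp\bigl(|h_n(1,0)-c|\le K\bigr)\longrightarrow0
 \qquad\text{for every }K<\infty .
\]
\item Suppose $\sS_0(\nu)=\infty$. Then there is no solution started in a bounded set. The last display holds with $\log\int u_n(1,x)\mu(\dd x)$ in place of $h_n(1,0)$, for every finite nonzero measure $\mu$ with bounded support.
\end{enumerate}
\end{theorem}

Part (ii) rules out convergence in law after any recentring, even along a subsequence or on an event of positive probability. Part (iii) shows that no normalization of $u_n(1,\cdot)$ converges to a nonzero random measure. Both follow from one inequality.

\begin{theorem}[Anti-concentration]\label{thm:anti}
Let $Z$ be a solution started at the origin, and let $J$ be an interval of length $w\ge1$. Then
\[
 \Pp(\log|Z|\in J)\le C_d\Bigl(\frac{w^{d+6}}{\sB(\nu)}\Bigr)^{1/(2d+12)} .
\]
If $Z$ is only started in $\{|x|\le\sqrt w\}$, the same bound holds with $\sS_0(\nu)$ in place of $\sB(\nu)$.
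\end{theorem}

\subsection{The same question for Schr\"odinger operators}

Now let $\xi$ be independent of time, with spectral measure $\nu$. Test potentials and their norms are defined as before, without the variable $t$. Let $\Omega$ be a bounded open subset of $\R^d$, or the torus $\R^d/\Z^d$; in the second case $\nu$ is carried by $2\pi\Z^d$. A smooth function means a smooth function on $\R^d$, periodic in the case of the torus.

We describe a semibounded self-adjoint operator on the real space $L^2(\Omega)$ by its quadratic form $\cE$, equal to $+\infty$ off the form domain. The bottom of its spectrum is $\Lambda(\cE)$, and $\cE+f$ is the form $\cE(\psi)+\int f\psi^2$. Measurability refers to the strong resolvent topology.

\begin{definition}[Hamiltonian]\label{def:hamiltonian}
A \emph{Hamiltonian with spectral measure $\nu$} is a random semibounded self-adjoint operator whose form has the following properties.
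\begin{itemize}[leftmargin=2.6em]
\item[(N$'$)] For every finite orthonormal family $f_1,\dots,f_n$ of real test potentials, $\cE$ has the law of $\cE^0+\sum_jg_jf_j$, where $g$ is standard Gaussian and independent of $\cE^0$.
\item[(L)] Almost surely, for all $\psi$ and all smooth $\chi_1,\dots,\chi_n$ with $\sum_j\chi_j^2=1$ on $\Omega$,
\[
 \sum_j\cE(\chi_j\psi)\le\cE(\psi)+\sum_j\int|\nabla\chi_j|^2\psi^2 .
\]
\end{itemize}
\end{definition}

For $-\Delta+V$ with bounded $V$ and Dirichlet, Neumann or periodic boundary conditions, (L) is an equality, the IMS localization formula \cite[Theorem~3.2]{CFKS}. It does not mention $V$, so no renormalization of the potential affects it. For $\rho\ge0$ put
\[
 \sA_\rho(\nu):=\iint_{|k|>\rho,\ |k-k'|<1}\frac{\nu(\dd k)\,\nu(\dd k')}{(1+|k|^2)^2}.
\]

\begin{theorem}[Obstruction to the Anderson Hamiltonian]\label{thm:anderson}
Let $d\ge1$ and let $\Omega$ and $\nu$ be as above.
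\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item For every Hamiltonian and every interval $J$ of length $w\ge1$,
\[
 \Pp\bigl(\Lambda(\cE)\in J\bigr)\le C_\Omega\Bigl(\frac{w^2}{\sA_{65\sqrt w}(\nu)}\Bigr)^{1/4}.
\]
\item If a Hamiltonian exists, then $\sA_0(\nu)<\infty$ and $\rho^{-4}\nu(|k|\le\rho)\to0$ as $\rho\to\infty$.
\item Suppose $\sA_0(\nu)=\infty$. Let $\xi_n$ be continuous stationary Gaussian fields whose spectral measures converge vaguely to $\nu$, and let $V_n$ be any bounded potential independent of $\xi_n$. Then the ground state energy $\Lambda_n$ of $-\Delta+\xi_n+V_n$ satisfies $\sup_c\Pp(|\Lambda_n-c|\le K)\to0$ for every $K<\infty$.
\end{enumerate}
\end{theorem}

For homogeneous noise the two theorems take the following form.

\begin{corollary}[Power-law noise]\label{cor:power}
Let $\nu(\dd k)=|k|^{2\gamma}\dd k$ with $\gamma>-d/2$.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
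\item The KPZ equation has a solution started at the origin if and only if
\[
 d+2\gamma<2\qquad\text{and}\qquad d+4\gamma<2 .
\]
If the second inequality fails, it has no solution started in a bounded set.
\item A Hamiltonian exists only if
\[
 d+2\gamma<4\qquad\text{and}\qquad d+4\gamma<4 .
\]
\end{enumerate}
\end{corollary}

In each pair the first inequality is subcriticality and the second is the finite-variance condition. On the line, $\gamma=\frac12-H$ is the noise of spatial Hurst index $H$, and KPZ is solvable exactly for $H>1/4$. For $0<H\le1/4$ the equation is subcritical and has no solution. For white noise, KPZ is solvable only in dimension one, and the Anderson Hamiltonian does not exist for $d\ge4$. It does exist for $d\le3$; see Remark~\ref{rem:labbe}.

\subsection{The mechanism behind the criterion}

Let $F$ denote $\log|Z|$ or $-\Lambda(\cE)$. It is a convex function of any finite set of noise coordinates. We add to the noise an independent Gaussian potential $\eta$ whose covariance has small Hilbert--Schmidt norm. Convex sets are stable under such a perturbation, in every dimension. Hence $F$ is unlikely to cross any prescribed level.

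On the other hand, $\eta$ can be chosen to raise $F$ by a large amount. For KPZ this requires that paths do not move too fast, since a fast path would average $\eta$ out. No such bound is assumed. We derive it from (G) by a recurrence argument, on the event that $F$ lies in a given interval. For the Anderson model, (L) lets us modulate a near-minimizer so that it follows the oscillations of $\eta$.

The two conclusions are compatible only if $F$ is unlikely to lie in the interval. Thus the second term of the perturbative expansion gives a lower bound for the fluctuations of the full nonlinear problem, although no expansion is ever performed.

\subsection{Relation to previous work and organization}

The Hilbert--Schmidt obstruction and its detection by oscillating Cameron--Martin packets come from \cite{Han}. There, locality and Chen's identity make a mixed difference of the area exactly bilinear, and polynomial anti-concentration applies. Here the functional is not a polynomial, and convexity replaces that identity. We assume the response to Cameron--Martin shifts in place of locality. Defining a renormalized object by this response is an idea of Shamov \cite{Shamov} for Gaussian multiplicative chaos.

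Lemma~\ref{lem:convex} is a version of Nazarov's bound on the Gaussian perimeter of convex sets \cite{Nazarov}, which extends that of Ball \cite{Ball}; we include a short proof. Fluctuation lower bounds by coupling with a nearby law were developed by Chatterjee \cite{Chatterjee}. Changes of covariance spread over many scales appear in the work of Giacomin, Lacoin and Toninelli \cite{GLT} and Lacoin \cite{Lacoin2010} on marginal disorder. Shear invariance is a standard tool for Brownian polymers; see \cite{Lacoin2011}.

On the positive side, $\sD<\infty$ characterizes square-integrable It\^o solutions when $R\ge0$ \cite{Dalang}. The range $H>1/4$ on the line is treated in \cite{HHLNT}, and on the circle by regularity structures in \cite{Hoshino}. Huang, L\^e and Nualart \cite{HLN} allow a spectral density $q$ on $\R$ with $\int q^2/(1+k^2)\,\dd k<\infty$, under a subadditivity assumption on $q$. Theorem~\ref{thm:kpz}(i) requires neither a sign on $R$ nor regularity of $\nu$. The necessity results known to us concern square-integrable solutions or individual diagrams. Singular Anderson Hamiltonians are constructed in \cite{AllezChouk,Labbe}, and from a convergent BPHZ model in \cite{MatsudaVanZuijlen}. The limits in the critical dimension obtained in \cite{CSZ,GabrielRosati} have vanishing coupling, so they do not conflict with our results.

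Part~1 proves the Gaussian stability estimate, the regularity of paths, and then the negative and positive halves of Theorem~\ref{thm:kpz}. Part~2 treats the Anderson Hamiltonian. Constants $c,C>0$ depend only on $d$ in Part~1, and only on $\Omega$ in Part~2.

\part{Gaussian stability and the KPZ equation}

\section{Convex sets under Hilbert--Schmidt perturbations}

The following estimate does not depend on the dimension, and it involves the Hilbert--Schmidt norm of the perturbation instead of its trace.

\begin{lemma}[Stability of convex sets]\label{lem:convex}
Let $g\sim N(0,I_n)$ and $\zeta\sim N(0,\Theta)$ be independent, with $\Theta$ positive definite, and put $\delta:=\|\Theta\|_{\HS}$. For every closed convex set $K\subset\R^n$,
\[
 \Pp(g\in K,\ g+\zeta\notin K)\le2\sqrt\delta .
\]
\end{lemma}

\begin{proof}
We may assume $K\ne\varnothing$ and $\delta\le1$. Put
\[
 \varrho(x):=\min_{y\in K}|\Theta^{-1/2}(x-y)|,\qquad \mathcal L:=\tr(\Theta\nabla^2).
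\]
In the coordinates $\Theta^{-1/2}x$, these are the Euclidean distance to a convex set and the Laplacian. Off $K$, the function $\varrho$ is therefore locally $C^{1,1}$, with $\nabla\varrho\cdot\Theta\nabla\varrho=1$ and $\mathcal L\varrho\ge0$ almost everywhere.

Fix $r>0$ and put $\ell:=\delta^{-1/2}$. Let $\phi(0)=0$, and let $\phi'$ rise linearly from $0$ to $1$ on $[0,r]$, fall linearly to $0$ on $[r,r+\ell]$, and vanish afterwards. Then $0\le\phi\le(r+\ell)/2$. Since $\varrho^2$ is $C^{1,1}$, so is $\Psi:=\phi\circ\varrho$, and $\mathcal L\Psi\ge\phi''(\varrho)\one_{\varrho>0}$ almost everywhere. Gaussian integration by parts and $\Var(g\cdot\Theta g)=2\delta^2$ give
\[
 \frac{\Pp(0<\varrho(g)\le r)}r-\frac1\ell
 \le\E\,\mathcal L\Psi(g)
 =\E\bigl[\Psi(g)(g\cdot\Theta g-\tr\Theta)\bigr]
 \le\delta(r+\ell).
\]
Hence $\Pp(0<\varrho(g)\le r)\le(2r+r^2)\sqrt\delta$.

Let $N$ be an independent standard normal variable. For $x\notin K$, a separating hyperplane gives $\Pp(x+\zeta\in K)\le\Pp(N\ge\varrho(x))$. Thus
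\[
 \Pp(g\notin K,\ g+\zeta\in K)\le\Pp(0<\varrho(g)\le N)
 \le\E[2N_++N_+^2]\sqrt\delta\le\tfrac32\sqrt\delta .
\]
The probability in the statement exceeds the left side by $\Pp(g\in K)-\Pp(g+\zeta\in K)$. The relative entropy of $N(0,I+\Theta)$ with respect to $N(0,I)$ is at most $\delta^2/4$. By Pinsker's inequality this difference is at most $\delta/2$.
\end{proof}

We apply the lemma to both models at once. For a solution and a real test potential $f$, put
\[
 F:=\log|Z|,\qquad F^f:=\log|e^fZ| .
\]
For a Hamiltonian put $F:=-\Lambda(\cE)$ and $F^f:=-\Lambda(\cE+f)$. In both cases $f\mapsto F^f$ is finite and convex.

\begin{proposition}[Level crossings are rare]\label{prop:stability}
Let $r\in\R$.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em]
\item For every real test potential $f$, one has $\Pp(F\le r<F^f)\le\|f\|$.
\item Let $(e_\alpha)$ be a finite orthogonal family of complex test potentials. Put
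\begin{equation}\label{eq:eta}
 \eta:=\sum_\alpha\bigl(\gamma_\alpha\re e_\alpha+\gamma_\alpha'\im e_\alpha\bigr),
\end{equation}
where the coefficients are standard normal and independent of everything else. Then
\[
 \Pp(F\le r<F^\eta)\le2\Bigl(\sum_\alpha\|e_\alpha\|^4\Bigr)^{1/4}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (ii), take an orthonormal basis $(f_j)$ of the real span of the $\re e_\alpha$ and $\im e_\alpha$. Then $\eta=\sum_j\zeta_jf_j$, where $\zeta$ has the positive definite covariance
\[
 \Theta=\tfrac12\sum_\alpha|e_\alpha\rangle\langle e_\alpha|
       +\tfrac12\sum_\alpha|\bar e_\alpha\rangle\langle\bar e_\alpha| .
\]
As $\nu$ is symmetric, complex conjugation preserves norms and orthogonality. Therefore $\|\Theta\|_{\HS}^2\le\sum_\alpha\|e_\alpha\|^4$. Use (N) or (N$'$) for the basis $(f_j)$ and condition on the residual. The event $\{F\le r\}$ becomes $\{g\in K\}$ for a closed convex set $K$, and $\{F^\eta>r\}$ becomes $\{g+\zeta\notin K\}$. Lemma~\ref{lem:convex} applies.

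For (i), use the single potential $f/\|f\|$. Now $K$ is an interval, and $\{g\in K,\ g+\|f\|\notin K\}$ confines $g$ to an interval of length at most $\|f\|$.
\end{proof}

\section{Galilean invariance forces diffusive increments}

We first check that the classical object satisfies Definition~\ref{def:solution}. Realize the noise as an isonormal process $\xi$ on the real Hilbert space
\[
 \mathfrak H:=\bigl\{\varphi\in L^2(\dd t\otimes\nu;\mathbb C):\varphi(t,-k)=\overline{\varphi(t,k)}\bigr\},
\]
and put $Y_\omega(t,k):=e^{-ik\cdot\omega_t}$. If $\nu$ is finite, $\omega\mapsto Y_\omega$ is continuous into $\mathfrak H$. The integral in \eqref{eq:FK} is then a jointly measurable version of $\xi(Y_\omega)$.

\begin{lemma}[Regular noise]\label{lem:regular}
If $\nu$ is finite and $\mu$ is finite and nonzero, then \eqref{eq:FK} is a solution.
\end{lemma}

\begin{proof}
Let $f_j$ be orthonormal real test potentials with densities $\varphi_j$, and put $g_j:=\xi(\varphi_j)$. Since $\langle\varphi_j,Y_\omega\rangle=f_j(\omega)$, the field $\xi(Y_\omega)-\sum_jg_jf_j(\omega)$ is independent of $g$. This gives (N). By the Cameron--Martin formula for $P_\mu$, the measure $\theta_aZ$ is \eqref{eq:FK} with $\xi(Y_{\omega+a})$ in place of $\xi(Y_\omega)$. Multiplication by $e^{-ik\cdot a_t}$ is an orthogonal map of $\mathfrak H$ that sends $Y_\omega$ to $Y_{\omega+a}$. This gives (G).
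\end{proof}

Now let $Z$ be any solution. Fix an interval $J=[r-w,r]$ with $w\ge1$, and write
\[
 E:=\{F\in J\},\qquad M:=Z/|Z|,\qquad \PJ(\cdot):=\E[\one_EM(\cdot)].
\]
Thus $\PJ$ is a measure on paths of total mass $\Pp(E)$. The next estimate holds at all time scales, however small $\Pp(E)$ may be.

\begin{lemma}[Diffusive increments]\label{lem:increments}
For all $0\le s<t\le1$ and $\lambda\ge1$,
\[
 \PJ\Bigl(|\omega_t-\omega_s|>\lambda\sqrt{w(t-s)}\Bigr)\le\frac C\lambda .
\]
\end{lemma}

\begin{proof}
Let $v$ be a signed coordinate vector and let $\dot a:=\sqrt{w/(t-s)}\,v\,\one_{[s,t]}$, so that $|a|^2=w$. Fix an integer $n\ge1$. Let $\mathcal R$ be the set of measures $Y$ with $\log|Y|\in J$ and $\log|\theta_{ja}Y|\notin J$ for all $1\le j\le n$. The events $\{\theta_{ia}Z\in\mathcal R\}$, $0\le i\le n$, are disjoint, and by (G) they have equal probability. Hence $\Pp(Z\in\mathcal R)\le1/n$.

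On $E\cap\{Z\notin\mathcal R\}$ there is $1\le j\le n$ with $\log|\theta_{ja}Z|\in J$. By \eqref{eq:theta},
\[
 \int e^{j\langle a,\omega\rangle}\,M(\dd\omega)
 =e^{j^2w/2}\frac{|\theta_{ja}Z|}{|Z|}\le e^{w+j^2w/2}.
\]
Markov's inequality gives $M(\langle a,\omega\rangle\ge3nw)\le e^{w(1+j^2/2-3nj)}\le e^{-n}$. Consequently
\[
 \PJ\Bigl(v\cdot(\omega_t-\omega_s)\ge3n\sqrt{w(t-s)}\Bigr)\le\frac2n .
\]
Sum over the $2d$ vectors $v$ and take $n=\lfloor\lambda/(3\sqrt d)\rfloor$. If this integer is zero, the assertion is trivial.
\end{proof}

\section{Spectral packets and nonexistence}

The criterion splits into a first-order part and a second-order part. Put $\sS:=\sum_{i\ge0}\sS_i$.

\begin{lemma}[Decomposition of the criterion]\label{lem:split}
One has $c\,\sS\le\sB\le C(\sS+\sD^2)$. Moreover, $\sB<\infty$ implies $\sD<\infty$.
\end{lemma}

\begin{proof}
We use $(1+|p|^2)^{-1}\asymp\sum_{i\ge0}4^{-i}\one_{|p|<2^i}$ with $p=k-k'$. The lower bound is immediate. In the upper bound, the terms with $|k|\ge2^i$ contribute at most $C\sS$. In the remaining terms $|k'|<2^{i+1}$, and summing over $i$ bounds them by $C\sD^2$. Finally, if $\nu\ne0$ and $\sB<\infty$, then $\int\nu(\dd k')/(1+|k-k'|^2)$ is finite for some $k$. This implies $\sD<\infty$.
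\end{proof}

In the next two proofs $\lambda\ge1$ is a free parameter and $L:=\lambda^4w$. A deterministic shift near the starting point detects the first-order part.

\begin{proposition}[First-order bound]\label{prop:first}
If $Z$ is started at the origin, then $\Pp(E)\le C(w^3/\sD)^{1/6}$.
\end{proposition}

\begin{proof}
Put $\tau(k):=L^{-1}(1+|k|^2)^{-1}$. Let $\sD_N>0$ be the integral defining $\sD$, restricted to $|k|\le N$. Define
\[
 f(t,x):=\frac{4wL}{\sD_N}\int_{|k|\le N}\one_{t\le\tau(k)}\cos(k\cdot x)\,\nu(\dd k).
\]
Then $\|f\|^2=16w^2L/\sD_N$. Also $f(\omega)=4w\int\cos(k\cdot\omega_t)\,\pi(\dd t,\dd k)$, where $\pi$ is a probability measure on $\{t\le\tau(k)\}$.

If $t\le\tau(k)$ and $|\omega_t|\le\lambda\sqrt{wt}$, then $|k\cdot\omega_t|\le1/\lambda$. By Lemma~\ref{lem:increments}, the $\PJ$-integral of $1-\cos(k\cdot\omega_t)$ is therefore at most $C/\lambda$. Averaging over $\pi$ gives $\PJ(f<2w)\le C/\lambda$. Hence $M(f\ge2w)\ge1/2$ on $E$, except on an event of probability $C/\lambda$. Whenever this holds,
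\[
 F^f\ge F+2w-\log2>F+w\ge r .
\]
Proposition~\ref{prop:stability}(i) yields
\[
 \Pp(E)\le\frac C\lambda+4\lambda^2\Bigl(\frac{w^3}{\sD_N}\Bigr)^{1/2}.
\]
Take $\lambda=(\sD_N/w^3)^{1/6}$; the desired bound is trivial if this number is less than one. Then let $N\to\infty$.
\end{proof}

For the second-order part we use packets built from $\nu$ itself. This is why no regularity of the spectral measure is needed.

\begin{proposition}[Second-order bound]\label{prop:second}
If $Z$ is started at the origin, then
\[
 \Pp(E)\le C\bigl(w^{5+d/2}/\sS\bigr)^{1/(2d+8)}.
\]
If $Z$ is started in $\{|x|\le\sqrt w\}$, the same holds with $\sS_0$ in place of $\sS$.
\end{proposition}

\begin{proof}
In the first case we use all indices $i\ge0$, and in the second case only $i=0$. Let $S>0$ be any finite number smaller than the corresponding sum of the $\sS_i$.

\emph{Step 1: the packets.}
For each $i$, partition $\R^d$ into congruent cubes $Q$ of diameter $2^i/\sqrt L$, with centres $k_Q$. For each such cube, divide the time interval $(4^{-i-1},4^{-i}]$ into
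\[
 n_Q:=\bigl\lceil L(1+4^{-i}|k_Q|^2)\bigr\rceil
\]
equal intervals $I$. For $\alpha=(i,Q,I)$ put
\[
 e_\alpha(t,x):=\one_I(t)\int_Qe^{ik\cdot x}\,\nu(\dd k),
 \qquad m_\alpha:=\|e_\alpha\|^2=|I|\,\nu(Q).
\]
The sets $I\times Q$ are disjoint, so these test potentials are orthogonal. For fixed $i$,
\[
 \sum_{Q,I}m_\alpha^2\ge\frac cL\sum_Q\frac{4^{-i}\nu(Q)^2}{4^i+|k_Q|^2}\ge cL^{-1-d/2}\,\sS_i .
\]
For the last inequality, each cube lies within distance $2^i$ of at most $CL^{d/2}$ cubes $Q'$. The weight $4^i+|k|^2$ is comparable on all of them, and $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$. We may therefore keep a finite family of nonzero packets with
\begin{equation}\label{eq:Sigma}
 \Sigma:=\sum_\alpha m_\alpha^2\ge cL^{-1-d/2}S .
\end{equation}
Let $b:=50w^2/\Sigma$, and let $\eta$ be the potential \eqref{eq:eta} built from the family $\sqrt b\,e_\alpha$. For a fixed path, $\eta(\omega)$ is centred Gaussian with variance
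\[
 V(\omega):=b\sum_\alpha|e_\alpha(\omega)|^2\le50w^2 .
\]

\emph{Step 2: most paths see the packets.}
Let $s$ be the left endpoint of $I$. For $t\in I$ put
\[
 X_\alpha(t):=\min\bigl\{2,\ \diam(Q)\,|\omega_t|+|k_Q|\,|\omega_t-\omega_s|\bigr\}.
\]
Then $|e^{i(k\cdot\omega_t-k_Q\cdot\omega_s)}-1|\le X_\alpha(t)$ for $k\in Q$. Since $(1-x)_+^2\ge1-2x$,
\[
 |e_\alpha(\omega)|^2\ge m_\alpha^2\Bigl(1-\frac2{|I|}\int_IX_\alpha(t)\,\dd t\Bigr).
\]
Thus $V\ge50w^2(1-2\bar X)$, where $\bar X$ is an average of the $X_\alpha(t)$ with deterministic weights.

Suppose $|\omega_t-\omega_0|\le\lambda\sqrt{wt}$ and $|\omega_t-\omega_s|\le\lambda\sqrt{w(t-s)}$. We have $t\le4^{-i}$, and either $\omega_0=0$, or $i=0$ and $|\omega_0|\le\sqrt w$. Hence $\diam(Q)|\omega_t|\le2/\lambda$. Also $|k_Q|^2|I|\le1/L$, so $|k_Q||\omega_t-\omega_s|\le1/\lambda$. Lemma~\ref{lem:increments} now bounds the $\PJ$-integral of each $X_\alpha(t)$ by $C/\lambda$. It follows that $\PJ(V<25w^2)\le C/\lambda$. Therefore
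\[
 E':=E\cap\bigl\{M(V\ge25w^2)\ge\tfrac12\bigr\}
 \qquad\text{satisfies}\qquad \Pp(E\setminus E')\le C/\lambda .
\]

\emph{Step 3: the perturbation raises $F$.}
Fix a realization of $Z$ in $E'$. If $V(\omega)\ge25w^2$, then $\eta(\omega)\ge5w$ with probability at least $1/7$. The variable $M(\eta\ge5w)\in[0,1]$ thus has mean at least $1/14$ over $\eta$. It is at least $1/28$ with probability at least $1/28$, and in that case
\[
 F^\eta\ge F+5w-\log28>F+w\ge r .
\]
By Proposition~\ref{prop:stability}(ii),
\[
 \tfrac1{28}\Pp(E')\le2(b^2\Sigma)^{1/4}\le Cw\,\Sigma^{-1/4}.
\]
With \eqref{eq:Sigma} this gives
\begin{equation}\label{eq:second}
 \Pp(E)\le\frac C\lambda+C\lambda^{1+d/2}\Bigl(\frac{w^{5+d/2}}S\Bigr)^{1/4}.
\end{equation}
Choose $\lambda=(S/w^{5+d/2})^{1/(2d+8)}$, which we may assume is at least one, and let $S$ increase to its supremum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anti}]
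We may assume that $w^{d+6}/\sB\le1$. By Lemma~\ref{lem:split}, either $\sS\ge c\sB$ or $\sD^2\ge c\sB$. Apply Proposition~\ref{prop:second} in the first case and Proposition~\ref{prop:first} in the second. The statement with $\sS_0$ follows from the second part of Proposition~\ref{prop:second}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}(ii)--(iii)]
If a solution of the stated kind existed, Theorem~\ref{thm:anti} would give $\Pp(\log|Z|\in J)=0$ for every sufficiently long bounded interval $J$. This is impossible, since $0<|Z|<\infty$.

Both $\sB$ and $\sS_0$ integrate a nonnegative lower semicontinuous function against $\nu\otimes\nu$. They are therefore lower semicontinuous under vague convergence. So $\sB(\nu_n)\to\infty$ in (ii) and $\sS_0(\nu_n)\to\infty$ in (iii). Apply Theorem~\ref{thm:anti} to the solutions provided by Lemma~\ref{lem:regular}.
\end{proof}

\begin{remark}[Without Galilean invariance]\label{rem:noG}
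Property (G) was used only in Lemma~\ref{lem:increments}. Suppose instead that the variables $|\omega_t-\omega_s|/\sqrt{t-s}$, $s<t$, form a tight family under the probability measure $\E M$. The same proofs apply, with $C/\lambda$ replaced by a quantity tending to zero as $\lambda\to\infty$. The two nonexistence statements therefore hold for every random measure that satisfies (N) and has diffusive increments in this sense, however it was obtained.
\end{remark}

\begin{remark}[The size of variance renormalization]
Let $d=1$ and $\gamma>1/4$. Mollify the noise $|k|^{2\gamma}\dd k$ in space at scale $\eps$ and multiply it by $\beta_\eps$. Then $\sS_0\asymp\beta_\eps^4\eps^{1-4\gamma}$. By Theorem~\ref{thm:anti}, the recentred heights can be tight only if $\beta_\eps=O(\eps^{\gamma-1/4})$. For $\gamma=1$ this is the factor $\eps^{3/4}$ under which limits are obtained in \cite{Hairer2025,DareiotisGerencser}.
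\end{remark}

\section{Construction of the solution when the criterion holds}

Assume now that $\sB(\nu)<\infty$, so that $\sD(\nu)<\infty$. For a real even multiplier $m$ with $m^2\nu$ finite, put
\[
 Z^m(\dd\omega):=\exp\bigl(\xi(mY_\omega)-\tfrac12\|mY_\omega\|^2\bigr)P(\dd\omega),
 \qquad P:=P_{\delta_0}.
\]
Write $Z_N$ for the case $m=\one_{|k|\le N}$, and $\nu_N$ for the restriction of $\nu$ to that ball. The main point is that the second chaos controls all the others.

We use Khas'minskii's lemma \cite[Lemma~B.1.2]{Simon} in the following form. If $X$ is a Brownian motion, $U\ge0$, and $\sup_x\E_x\int_0^TU(X_t)\dd t\le1/2$, then $\sup_x\E_x\exp\int_0^TU(X_t)\dd t\le2$.

\begin{lemma}[Uniform second moment]\label{lem:L2}
One has $\sup_N\E|Z_N|^2<\infty$.
\end{lemma}

\begin{proof}
Let $X$ be the difference of two independent standard Brownian motions, so that its generator is $\Delta$. Let $R_N$ be the covariance function of $\nu_N$. Then
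\[
 \E|Z_N|^2=\E\exp\int_0^1R_N(X_t)\,\dd t .
\]
For an integer $\beta\ge1$ put $\phi:=(\beta-\Delta)^{-1}R_N$. This function is smooth and $|\phi|\le\sD$. It\^o's formula gives
\[
 \int_0^1R_N(X_t)\,\dd t
 =\phi(X_0)-\phi(X_1)+\beta\int_0^1\phi(X_t)\,\dd t+\mathcal M_1
 \le(2+\beta)\sD+\mathcal M_1,
\]
where $\mathcal M$ is a martingale with bracket $2\int_0^t|\nabla\phi|^2(X_s)\dd s$. By Cauchy--Schwarz and the exponential martingale,
\[
 \bigl(\E e^{\mathcal M_1}\bigr)^2\le\E\exp\Bigl(4\int_0^1|\nabla\phi|^2(X_t)\,\dd t\Bigr).
\]
In Fourier variables,
\begin{align*}
 \sup_x\,(\beta-\Delta)^{-1}|\nabla\phi|^2(x)
 &\le\iint\frac{|k|\,|k'|\;\nu(\dd k)\,\nu(\dd k')}{(\beta+|k|^2)(\beta+|k'|^2)(\beta+|k-k'|^2)}\\
 &\le\iint\frac{\nu(\dd k)\,\nu(\dd k')}{(\beta+|k|^2)(\beta+|k-k'|^2)}=:\sB_\beta .
\end{align*}
The second line uses $2xy\le x^2+y^2$ and the symmetry between $k$ and $k'$. By dominated convergence $\sB_\beta\to0$ as $\beta\to\infty$. Choose $\beta$, independently of $N$, with $4e\sB_\beta\le1/2$. Then
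\[
 \sup_x\E_x\int_0^{1/\beta}4|\nabla\phi|^2(X_t)\,\dd t\le4e\sB_\beta\le\tfrac12 .
\]
Khas'minskii's lemma and the Markov property give $(\E e^{\mathcal M_1})^2\le2^\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}(i)]
\emph{The limiting measure.}
For $G\in L^1(P)$, the integrals $Z_N(G)$ form a martingale in $N$ with mean $P(G)$. Choose compact sets $K_j\subset\cW$ with $P(K_j^c)\le4^{-j}$. Doob's inequality gives $\Pp(\sup_NZ_N(K_j^c)>2^{-j})\le2^{-j}$, so the sequence $(Z_N)$ is almost surely tight. Martingale convergence on a countable determining class shows that it converges weakly, almost surely, to a finite measure $Z$.

By Lemma~\ref{lem:L2}, $Z_N(G)\to Z(G)$ in $L^2$ for bounded continuous $G$. Hence $\E Z=P$. Since $Z_N$ and $Z$ have the same mean measure, approximation in $L^1(P)$ gives $Z_N(G)\to Z(G)$ in $L^1$ for every $G\in L^1(P)$.

\emph{The two properties.}
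For bounded $G$ the integrand in \eqref{eq:theta} belongs to $L^1(P)$. So (G) passes from $Z_N$ to $Z$. Next fix orthonormal real test potentials $f_j$ with densities $\varphi_j$, and put $g_j:=\xi(\varphi_j)$. For large $N$, the measure $e^{-\sum g_jf_j}Z_N$ is independent of $g$, as in Lemma~\ref{lem:regular}. The weight is bounded and continuous on $\cW$, so $Z^0:=e^{-\sum g_jf_j}Z$ is also independent of $g$. This is (N).

The event $\{Z=0\}=\{Z^0=0\}$ is thus independent of every such vector $g$. These vectors generate the noise, so the event is trivial. It has probability zero because $\E|Z|=1$.

\emph{Other regularizations.}
The kernel of order $n$ in the chaos expansion of $|Z^m|$ is
\[
 \frac1{n!}\prod_{j=1}^nm(k_j)\int\exp\Bigl(-i\sum_{j=1}^nk_j\cdot\omega_{t_j}\Bigr)P(\dd\omega).
\]
By Lemma~\ref{lem:L2} and monotone convergence, the series with $m=1$ converges in $L^2$, and its sum is $|Z|$. Dominated convergence gives $|Z^{m_n}|\to|Z|$ in $L^2$. Since $|Z|>0$, the logarithms converge in probability.
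\end{proof}

\part{The Anderson Hamiltonian}

\section{Localization and the variance condition}

Property (L) takes the place of Galilean invariance. It gives a deterministic inequality that holds however concentrated the low-energy states may be.

\begin{lemma}[Modulation of a trial state]\label{lem:modulation}
Let $\cE$ satisfy \textup{(L)} and let $\|\psi\|_{L^2}=1$. For every bounded potential $\eta$ and every smooth $v$ with $|v|\le1/2$,
\[
 \min\bigl\{\Lambda(\cE+\eta),\Lambda(\cE-\eta)\bigr\}
 \le\cE(\psi)-\int\eta v\psi^2+\frac13\int|\nabla v|^2\psi^2 .
\]
\end{lemma}

\begin{proof}
Put $\chi_\pm:=\sqrt{(1\pm v)/2}$. Then $\chi_+^2+\chi_-^2=1$ and $\chi_+^2-\chi_-^2=v$. Moreover,
\[
 |\nabla\chi_+|^2+|\nabla\chi_-|^2=\frac{|\nabla v|^2}{4(1-v^2)}\le\frac{|\nabla v|^2}3 .
\]
Test $\cE-\eta$ on $\chi_+\psi$ and $\cE+\eta$ on $\chi_-\psi$. Add the two inequalities and use (L).
\end{proof}

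\begin{proof}[Proof of Theorem~\ref{thm:anderson}(i)]
Put $V:=4000w$. Choose $r_0\ge1$ with $\Omega\subset\{|x|\le r_0\}$, identifying the torus with a fundamental domain. Partition $\R^d$ into congruent cubes $Q$ of diameter $1/(2r_0)$, and put
\[
 e_Q(x):=\int_Qe^{ik\cdot x}\,\nu(\dd k),\qquad \kappa_Q:=1+\sup_{k\in Q}|k| .
\]
On $\Omega$ we have $\frac12\nu(Q)\le|e_Q|\le\nu(Q)$ and $|\nabla e_Q|\le\kappa_Q\nu(Q)$.

Let $A>0$ be any finite number smaller than $\sA_{65\sqrt w}(\nu)$. As in Step~1 of Proposition~\ref{prop:second}, there is a finite family of cubes with $\nu(Q)>0$ and $\kappa_Q^2\ge V$ such that
\[
 \Sigma:=\sum_Q\nu(Q)^2\kappa_Q^{-4}\ge cA .
\]
Let $b:=V/\Sigma$ and $\zeta_Q:=\gamma_Q\re e_Q+\gamma_Q'\im e_Q$, with independent standard normal coefficients. Define
\[
 \eta:=\sqrt b\sum_Q\kappa_Q^{-1}\zeta_Q,\qquad y:=\sqrt b\sum_Q\kappa_Q^{-3}\zeta_Q .
\]
At every point of $\Omega$,
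\begin{equation}\label{eq:pointwise}
 \E[\eta y]\ge V/4,\qquad \E|\nabla y|^2\le V,\qquad \E y^2\le1 .
\end{equation}

Fix a realization of $\cE$ and a normalized $\psi$ with $\cE(\psi)\le\Lambda(\cE)+1$. Until the last paragraph, probabilities refer to the Gaussian coefficients alone. Consider the seminorm
\[
 \mathcal N(\eta):=\sup\Bigl\{\int\eta v\psi^2:\ v\text{ smooth},\ |v|\le\tfrac12,\ \int|\nabla v|^2\psi^2\le V\Bigr\}.
\]
Take $v=\frac12\sin y$. Gaussian integration by parts and \eqref{eq:pointwise} give
\[
 \E[\eta v]=\tfrac12\E[\eta y]\,e^{-\E y^2/2}\ge V/16 .
\]
Rescaling $v$ when its gradient is too large, we also have
\[
 \int\eta v\psi^2\le\mathcal N(\eta)\Bigl(1+\frac1V\int|\nabla v|^2\psi^2\Bigr)^{1/2}.
\]
The expression in parentheses has mean at most $5/4$. Cauchy--Schwarz therefore gives $\|\mathcal N(\eta)\|_{L^2}\ge V/18$.

The $L^4$ and $L^2$ norms of a seminorm of a centred Gaussian vector are comparable, with an absolute constant \cite[Corollary~3.2]{LedouxTalagrand}. By the Paley--Zygmund inequality, $\mathcal N(\eta)\ge V/36$ with probability at least an absolute constant $c_0>0$. On this event, apply Lemma~\ref{lem:modulation} to $v/24$ and optimize over the functions $v$ allowed in the definition of $\mathcal N$. We obtain
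\[
 \min_\pm\Lambda(\cE\pm\eta)
 \le\Lambda(\cE)+1-\frac V{864}+\frac V{1728}<\Lambda(\cE)-w .
\]
Since $\eta$ is symmetric, $F^\eta>F+w$ with probability at least $c_0/2$, for almost every realization of $\cE$.

Let $r$ be the right endpoint of $-J$. The packets $\sqrt b\,\kappa_Q^{-1}e_Q$ are orthogonal, and the fourth powers of their norms sum to $b^2\Sigma=V^2/\Sigma$. Proposition~\ref{prop:stability}(ii) gives
\[
 \frac{c_0}2\,\Pp\bigl(\Lambda(\cE)\in J\bigr)\le\Pp(F\le r<F^\eta)\le2\Bigl(\frac{V^2}\Sigma\Bigr)^{1/4}.
\]
Let $A$ increase to $\sA_{65\sqrt w}(\nu)$.
\end{proof}

\section{Small wells and subcriticality}

The second necessary condition has a different origin. If it fails, a deep narrow well can be added to the potential at bounded Cameron--Martin cost.

\begin{proposition}[Necessity of subcriticality]\label{prop:wells}
If a Hamiltonian exists, then $\rho^{-4}\nu(|k|\le\rho)\to0$ as $\rho\to\infty$.
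\end{proposition}

\begin{proof}
Suppose that $\nu(|k|\le\rho)\ge\sigma\rho^4$ for some $\sigma>0$, along a sequence $\rho\to\infty$. For each $\rho$ choose smooth $\chi_1,\dots,\chi_n$, with $n\le C\rho^d$, such that on $\Omega$
\[
 \sum_j\chi_j^2=1,\qquad 1+\sum_j|\nabla\chi_j|^2\le C_1\rho^2,
\]
and $\chi_j$ is supported in a ball $B_j$ of radius $1/\rho$ with centre $x_j$. Put $K:=4C_1+2$ and
\[
 f_j(x):=\frac{K\rho^2}{\nu(|k|\le\rho)}\int_{|k|\le\rho}\cos\bigl(k\cdot(x-x_j)\bigr)\,\nu(\dd k).
\]
Then $\|f_j\|^2\le K^2/\sigma$, and $f_j\ge K\rho^2/2$ on $B_j$.

Fix a realization of $\cE$, write $\Lambda=\Lambda(\cE)$, and choose a normalized $\psi$ with $\cE(\psi)\le\Lambda+1$. The same $\psi$ is used for all $\rho$. The numbers $a_j:=\cE(\chi_j\psi)-\Lambda\|\chi_j\psi\|^2$ are nonnegative, and by (L) their sum is at most $C_1\rho^2$. Call $j$ \emph{good} if $\chi_j\psi\ne0$ and $a_j\le2C_1\rho^2\|\chi_j\psi\|^2$. Then $\sum_{j\text{ good}}\|\chi_j\psi\|^2\ge1/2$.

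The good balls thus carry at least half of the mass of $\psi^2$. Since $\psi^2$ is integrable, their total volume is bounded below independently of $\rho$. So is the proportion of good indices. For a good index, testing on $\chi_j\psi$ gives $\Lambda(\cE-f_j)\le\Lambda-\rho^2$. By Fatou's lemma,
\begin{equation}\label{eq:fatou}
 \liminf_{\rho\to\infty}\frac1n\sum_{j=1}^n\Pp\bigl(\Lambda(\cE-f_j)\le\Lambda(\cE)-\rho^2\bigr)>0 .
\end{equation}
On the other hand, (N$'$), the one-dimensional Cameron--Martin formula and Cauchy--Schwarz bound each term by
\[
 \Pp\bigl(\Lambda(\cE)>\rho^2/2\bigr)
 +e^{K^2/(2\sigma)}\,\Pp\bigl(\Lambda(\cE)\le-\rho^2/2\bigr)^{1/2}.
\]
This tends to zero, which contradicts \eqref{eq:fatou}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anderson}(ii)--(iii)]
If $\sA_0(\nu)=\infty$, then $\sA_\rho(\nu)=\infty$ for every $\rho$, because $\nu$ is locally finite. Part (i) would then make every bounded interval null for $\Lambda(\cE)$. Together with Proposition~\ref{prop:wells}, this proves (ii).

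The operator $-\Delta+\xi_n+V_n$ satisfies (L) by the IMS formula. It satisfies (N$'$) for the spectral measure $\nu_n$ of $\xi_n$, by orthogonal decomposition of the Gaussian field. Lower semicontinuity gives $\sA_\rho(\nu_n)\to\infty$ for every $\rho$. So (iii) follows from (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
Here $\sD<\infty$ exactly when $d+2\gamma<2$, and $\sS_0<\infty$ exactly when $d+4\gamma<2$. Scaling gives $\sS_i=4^{i(d+2\gamma-2)}\sS_0$. Part (i) follows from Lemma~\ref{lem:split} and Theorem~\ref{thm:kpz}. Likewise $\sA_0<\infty$ exactly when $d+4\gamma<4$, and $\nu(|k|\le\rho)$ is a multiple of $\rho^{d+2\gamma}$. Part (ii) follows from Theorem~\ref{thm:anderson}(ii).
\end{proof}

\begin{remark}[Sharpness for white noise]\label{rem:labbe}
Let $d\le3$, and work on a cube with Dirichlet or periodic boundary conditions. Labb\'e \cite{Labbe} proves that, for mollified white noise and suitable constants, $-\Delta+\xi_\eps+C_\eps$ converges in probability in the norm resolvent sense. The limit is semibounded and the eigenvalues converge.

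This limit is a Hamiltonian in the sense of Definition~\ref{def:hamiltonian}. Along a subsequence the forms converge almost surely in the sense of Mosco. Applying (L) to a recovery sequence for $\psi$ and using lower semicontinuity gives (L) for the limit. Property (N$'$) passes to the limit because mollified test potentials converge uniformly. Thus, on such a cube, the white-noise Anderson Hamiltonian exists if and only if $d\le3$.
\end{remark}

\section{Conclusion}

For the KPZ equation with Gaussian noise that is white in time, the second Wiener chaos decides existence. If its variance is finite, the whole chaos series converges and defines a solution. If it is infinite, there is no solution in the sense of Definition~\ref{def:solution}, and no recentring makes the spatially regularized heights tight. For power-law noise the necessary conditions are
\[
 \begin{array}{l|c|c}
  &\text{subcriticality}&\text{finite variance}\\ \hline
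  \text{KPZ equation}&d+2\gamma<2&d+4\gamma<2\\[1mm]
  \text{Anderson Hamiltonian}&d+2\gamma<4&d+4\gamma<4 .
 \end{array}
\]
These are the hypotheses under which the two models are currently constructed. For these models, then, the hypotheses describe the equations themselves and cannot be removed by a better method.

Our results have definite limits. The KPZ obstruction concerns point values of $h$ and spatial averages of $e^h$; it does not address $h$ as a distribution. The hypothesis of Theorem~\ref{thm:kpz}(iii) is stronger than $\sB=\infty$, in agreement with the measure-valued solutions of Mueller and Tribe \cite{MuellerTribe} on the critical line $d+2\gamma=2$, $d\ge3$. Approximations that break Galilean invariance are covered only through their limits, as in Remark~\ref{rem:noG}. For the Anderson model we assume semiboundedness, and for general $\nu$ we prove only necessity. Finally, both proofs use convexity in the noise, so the corresponding question for equations such as the generalized parabolic Anderson model remains open.

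\end{document}
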